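\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Isom}{\operatorname{Isom}}

\title[Non-algebraic Anosov flows with volume of maximal entropy]{Non-algebraic real-analytic Anosov flows whose volume has maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct real-analytic volume-preserving Anosov flows on closed four-manifolds for which the volume is the measure of maximal entropy, and no finite cover of which is orbit equivalent to an algebraic Anosov flow. Thus entropy rigidity, which holds in dimension three and for geodesic flows in negative curvature, fails in dimension four even topologically. The flows have constant Lyapunov exponents, are conformal on the stable bundle, and have a real-analytic unstable bundle, so the classification of uniformly quasiconformal Anosov flows does not extend to codimension one either. More generally, we show that every topological Anosov flow built by Fenley, Mann and Potrie from an invariant Peano curve of a closed hyperbolic manifold has these properties, without any change of time, in a suitable real-analytic structure.
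\end{abstract}
\maketitle

\section{Introduction}

Two conditions are known to single out the algebraic examples within large classes of Anosov flows. One is that an invariant volume has maximal entropy. The other is that the derivative acts conformally on the stable and unstable bundles. We show that in dimension four the two conditions together do not force a flow to be algebraic, even up to orbit equivalence and even when the flow is real-analytic.

All flows below are on closed connected manifolds. We write $E^{s}\oplus\R X\oplus E^{u}$ for the splitting of an Anosov flow with generator $X$. A \emph{volume} is a probability measure with a smooth positive density, and an \emph{orbit equivalence} is a homeomorphism that takes orbits to orbits. We use the standard notion of an algebraic flow, which goes back to Tomter \cite{To}.

\begin{defn}\label{def:algebraic}
An Anosov flow is \emph{algebraic} if it has the form $\Lambda gK\mapsto\Lambda ga_{t}K$ on $\Lambda\backslash G/K$. Here $G$ is a Lie group, $K$ is a compact subgroup, $\Lambda$ is a discrete subgroup acting freely and cocompactly on $G/K$, and $a_{t}$ is a one-parameter subgroup centralizing $K$.
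\end{defn}

The entropy problem begins with Katok \cite{Ka}, who proved that the Liouville measure of a closed negatively curved surface has maximal entropy only if the curvature is constant. His conjecture that in higher dimensions this condition characterizes locally symmetric metrics is proved in the recent preprint \cite{OA}. Foulon \cite{Fo} extended Katok's theorem to three-dimensional contact Anosov flows, and conjectured that every smooth volume-preserving Anosov flow in dimension three whose volume has maximal entropy is, up to finite covers, smoothly conjugate to an algebraic flow. This is now a theorem, by an argument of De Simoi, Leguil, Vinhage and Yang \cite{DLVY} that was corrected and completed by Gogolev \cite{Go}.

For general volume-preserving Anosov flows in higher dimensions one cannot expect a smooth conjugacy, as is pointed out in \cite{DLVY}. For instance, one may perturb a hyperbolic toral automorphism by a map that preserves each unstable leaf and its volume, and then suspend. Examples of this kind are still orbit equivalent to algebraic flows, by structural stability. They leave open the topological form of the problem: \emph{if the volume of a smooth Anosov flow has maximal entropy, is a finite cover of the flow orbit equivalent to an algebraic one?} Our first theorem answers this negatively, starting in the lowest possible dimension.

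\begin{thm}\label{entropy}
For every $k\geq0$ there is a mixing real-analytic Anosov flow on a closed manifold of dimension $4+8k$ such that
\begin{enumerate}
\item its measure of maximal entropy is a real-analytic volume;
\item no finite cover of it is orbit equivalent to an algebraic Anosov flow.
\end{enumerate}
For $k=0$ there is such a flow on a circle bundle over any closed orientable hyperbolic $3$-manifold that fibers over the circle.
\end{thm}

Regularity is the essential point here. By Parry's synchronization \cite{Pa}, any volume-preserving Anosov flow has a time change whose measure of maximal entropy is equivalent to volume. That time change is in general not smooth, as the three-dimensional theorem shows.

The second problem concerns \emph{uniformly quasiconformal} Anosov flows, those for which $\|D\varphi^{t}|_{E_{x}}\|\,\|(D\varphi^{t}|_{E_{x}})^{-1}\|$ is bounded in $x$ and $t$ for both $E=E^{s}$ and $E=E^{u}$. When both bundles have dimension at least two, these flows are the subject of classification theorems of Sadovskaya \cite{Sa} and Fang \cite{F1,F2}, in which the only models up to orbit equivalence and finite covers are toral suspensions and geodesic flows of hyperbolic manifolds. In codimension one, Fang proved that a smooth volume-preserving uniformly quasiconformal Anosov flow is still of one of these two types, provided that both $E^{s}$ and $E^{u}$ are $C^{\infty}$ \cite[Theorem 3]{F1}. We show that this proviso cannot be dropped, nor imposed only on the one-dimensional bundle.

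\begin{thm}\label{conformal}
The four-dimensional flows of Theorem \ref{entropy} can be chosen to be uniformly quasiconformal, with Lyapunov exponents $2,0,-1,-1$ along every orbit and with $E^{u}$ real-analytic.
\end{thm}

Both theorems follow from a result about group invariant sphere-filling curves. Let $M=\Gamma\backslash\HH^{n+1}$ be a closed hyperbolic manifold with $n\geq2$, and let $S^{n}$ be the sphere at infinity.

\begin{defn}\label{def:peano}
An \emph{invariant Peano curve} for $M$ is a minimal action of $\Gamma$ on $S^{1}$ by homeomorphisms, together with a continuous $\Gamma$-equivariant map $c:S^{1}\to S^{n}$.
\end{defn}

The map $c$ is onto, because $\Gamma$ acts minimally on $S^{n}$. The basic examples are due to Cannon and Thurston \cite{CT}. Suppose that $M$ is an orientable $3$-manifold that fibers over the circle with fiber $\Sigma$. Then $\Gamma$ acts by conjugation on $\pi_{1}(\Sigma)$, and hence minimally on the circle $\partial\pi_{1}(\Sigma)$. Their theorem says that the inclusion $\pi_{1}(\Sigma)\to\Gamma$ extends to a continuous equivariant map $\partial\pi_{1}(\Sigma)\to S^{2}$.

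Given an invariant Peano curve, Fenley, Mann and Potrie \cite{FMP} consider the closed topological manifold
\[
N=\Gamma\backslash(\HH^{n+1}\times S^{1})
\]
and the continuous flow $\varphi^{t}$ on $N$ that fixes $\eta\in S^{1}$ and moves $x\in\HH^{n+1}$ at unit speed along the geodesic towards $c(\eta)$. Sending $(x,\eta)$ to the unit vector at $x$ that points to $c(\eta)$ defines a continuous surjection $f:N\to T^{1}M$, which intertwines $\varphi^{t}$ with the geodesic flow. Our main theorem is the following.

\begin{thm}\label{main}
For every invariant Peano curve, $N$ has a real-analytic structure, compatible with its topology, with the following properties.
\begin{enumerate}
\item The flow $\varphi^{t}$ is a real-analytic Anosov flow with $\dim E^{s}=n$ and $\dim E^{u}=1$. For some continuous Riemannian metric and all $t\in\R$,
\[
\|D\varphi^{t}v\|=e^{-t}\|v\|\quad(v\in E^{s}),\qquad \|D\varphi^{t}v\|=e^{nt}\|v\|\quad(v\in E^{u}).
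\]
\item The flow preserves a real-analytic volume $\mu$, and $f_{*}\mu$ is the Liouville measure.
\item The bundle $E^{u}$ is real-analytic. If $\Gamma$ preserves the orientation of $S^{1}$, then $E^{u}$ is spanned by a real-analytic vector field $U$ that preserves $\mu$ and satisfies $\varphi^{t}_{*}U=e^{nt}U$.
\item The manifold $N$ is the total space of a smooth circle bundle over $M$.
\end{enumerate}
\end{thm}

The closest previous work is \cite{FMP}, where $\varphi^{t}$ is used to disprove Verjovsky's conjecture that codimension one Anosov flows in dimension at least four are orbit equivalent to suspensions. It is shown there that $\varphi^{t}$ is a topological Anosov flow. It is also shown that, if almost every point of $S^{n}$ has a single preimage under $c$, then $\varphi^{t}$ is orbit equivalent to a smooth Anosov flow. Following an idea of Tholozan, the authors parametrize $S^{1}$ by the pullback of the visual measure, and they then perturb the flow to make it smooth. By a theorem of Asaoka \cite{As} the smooth flow can be taken to preserve a volume. These perturbations do not retain the exact rates of expansion and contraction on which Theorems \ref{entropy} and \ref{conformal} depend.

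We use the same kind of measure on $S^{1}$, but we do not perturb the flow. The new step is to give up the point $x\in\HH^{n+1}$ as a smooth coordinate. We record instead the unstable horosphere through $x$, together with the volume that the Peano curve sweeps out on that horosphere. On a single unstable leaf this is the familiar parametrization by a uniformly expanding measure, as in the work of Marcus \cite{Ma}. What we observe is that two such coordinates differ by an integral of a real-analytic kernel over an arc of the curve. They are therefore analytically compatible, however wild the curve may be.

The stable bundle of our flows is not $C^{1}$. Indeed, Ghys \cite{Gh} proved that a codimension one Anosov flow in dimension at least four with $E^{s}\oplus E^{u}$ of class $C^{1}$ is a suspension. We also note that none of our flows is contact, since $\dim E^{s}\neq\dim E^{u}$. They do not decide whether Foulon's theorem extends to contact Anosov flows in higher dimensions.

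\section{Reduction to Theorem \ref{main}}\label{reduction}

In this section we assume Theorem \ref{main} and deduce Theorems \ref{entropy} and \ref{conformal}. We refer to \cite{FH} for the standard facts about Anosov flows that we use.

A \emph{reversed pair} for a flow is a pair of closed orbits, each traversed a positive number of times in the direction of the flow, such that the first is freely homotopic to the inverse of the second.

\begin{lem}\label{algebraic}
If an algebraic Anosov flow has a reversed pair, then $\dim E^{s}=\dim E^{u}$.
\end{lem}

\begin{proof}
We use the notation of Definition \ref{def:algebraic}. The tangent bundle of $\Lambda\backslash G/K$ is $(\Lambda\backslash G)\times_{K}(\mathfrak g/\mathfrak k)$, and the derivative of the flow is $[g,v]\mapsto[ga_{t},\Ad(a_{-t})v]$. Moreover $\Ad(a_{t})$ is the identity on $\mathfrak k$. So for $T>0$ the operator $\Ad(a_{T})$ on $\mathfrak g$ has exactly $\dim E^{s}$ eigenvalues outside the unit circle and $\dim E^{u}$ eigenvalues inside it, counted with multiplicity.

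A free homotopy class of loops determines a conjugacy class in $\Lambda$, through the covering $G/K\to\Lambda\backslash G/K$. For a closed orbit traversed in time $T>0$, this class contains an element $\lambda$ with $\lambda gK=ga_{T}K$ for some $g\in G$. Thus $g^{-1}\lambda g=a_{T}b$ with $b\in K$. The operator $\Ad(b)$ commutes with $\Ad(a_{T})$ and has all of its eigenvalues on the unit circle. Hence $\Ad(\lambda)$ has $\dim E^{s}$ eigenvalues outside the unit circle and $\dim E^{u}$ inside it. For a reversed pair this count applies to both $\lambda$ and $\lambda^{-1}$, so the two dimensions are equal.
\end{proof}

The next fact is observed in \cite{FMP}. We include a short proof.

\begin{lem}\label{pair}
The flow $\varphi^{t}$ has a reversed pair.
\end{lem}

\begin{proof}
Since $\varphi^{t}$ is Anosov, it has a closed orbit. A lift of this orbit has the form $A\times\{p\}$, where $A$ is the axis of an element $\gamma\in\Gamma$ that fixes $p\in S^{1}$ and has attracting fixed point $\gamma^{+}=c(p)$. Replacing $\gamma$ by $\gamma^{2}$, we may assume that it preserves the orientation of $S^{1}$.

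Let $\gamma^{-}$ be the repelling fixed point. The set $c^{-1}(\gamma^{-})$ is compact, nonempty and $\gamma$-invariant, and it does not contain $p$. Let $q$ be its first point after $p$ in the positive direction. Then $\gamma$ fixes $q$ and preserves the arc $[p,q]$. The quotient $\langle\gamma\rangle\backslash(A\times[p,q])$ is an annulus that maps continuously to $N$. Both of its boundary circles map to closed orbits. The flow runs towards $\gamma^{+}$ on $A\times\{p\}$ and towards $\gamma^{-}$ on $A\times\{q\}$, so these orbits form a reversed pair.
\end{proof}

\begin{prop}\label{criterion}
Let $\psi^{t}$ be a smooth Anosov flow that preserves a volume, has a reversed pair, and satisfies $\dim E^{s}\neq\dim E^{u}$. Suppose that for some constant $h$ and some continuous Riemannian metric we have $|\det D\psi^{t}|_{E^{u}}|=e^{ht}$ everywhere. Then the volume is mixing, has entropy $h$, and is the unique measure of maximal entropy. No finite cover of $\psi^{t}$ is orbit equivalent to an algebraic Anosov flow.
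\end{prop}

\begin{proof}
The sum of the positive Lyapunov exponents equals $h$ for every invariant probability measure. By Ruelle's inequality \cite{Ru} every such measure has entropy at most $h$. By Pesin's formula \cite{Pe} the volume has entropy exactly $h$. A volume-preserving Anosov flow is transitive, so its measure of maximal entropy is unique.

A smooth volume-preserving Anosov flow is either mixing or a suspension \cite{An}. For a suspension there is a map to the circle that has positive degree on every closed orbit, which excludes a reversed pair. So $\psi^{t}$ is mixing.

Every finite cover of $\psi^{t}$ has a reversed pair: for a cover of degree $d$, traverse both orbits $d!$ times and lift the homotopy. An orbit equivalence takes reversed pairs to reversed pairs. An orbit equivalence of Anosov flows also preserves the pair of weak foliations, and hence the unordered pair $\{\dim E^{s},\dim E^{u}\}$. The last assertion now follows from Lemma \ref{algebraic}.
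\end{proof}

By Lemma \ref{pair}, the proposition applies to every flow in Theorem \ref{main}, with $h=n$.

\begin{proof}[Proof of Theorems \ref{entropy} and \ref{conformal}]
Apply Theorem \ref{main} and Proposition \ref{criterion} to the Cannon--Thurston curve of a closed orientable fibered hyperbolic $3$-manifold. This proves Theorem \ref{conformal} and the case $k=0$ of Theorem \ref{entropy}.

For $k\geq1$ we pass to a flat torus bundle, as Tomter \cite{To} did for geodesic flows. Let $\mathcal O$ be an order in a quaternion division algebra over $\Q(i)$. Then $\mathcal O$ embeds as an additive lattice in $M_{2}(\C)$, and its elements of reduced norm one form a cocompact lattice in $SL(2,\C)$; see \cite[Chapter 8]{MR}. By Selberg's lemma and Agol's virtual fibering theorem \cite{Ag}, this lattice has a torsion-free subgroup $\Gamma$ of finite index such that $\Gamma\backslash\HH^{3}$ fibers over the circle. Let $N$ and $\varphi^{t}$ be associated with its Cannon--Thurston curve, and lift the analytic structure of $N$ to $\widehat N=\HH^{3}\times S^{1}$.

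The group $\Gamma$ acts by left multiplication on $V=M_{2}(\C)^{k}=(\C^{2})^{2k}$ and preserves the lattice $\mathcal O^{k}$. Put
\[
N_{k}=\Gamma\backslash\bigl(\widehat N\times V/\mathcal O^{k}\bigr),\qquad \psi^{t}(z,y)=(\varphi^{t}z,y).
\]
This is a real-analytic flow on a closed connected manifold of dimension $4+8k$. It preserves the analytic volume given locally by the product of $\mu$ and Haar measure. The tangent bundle of $N_{k}$ is the direct sum of two invariant subbundles, the pullback of $TN$ and the vertical bundle with fiber $V$.

Identify $T^{1}\HH^{3}$ with $SL(2,\C)/U(1)$, where $U(1)$ is the diagonal unitary subgroup, so that the geodesic flow is right multiplication by $\operatorname{diag}(e^{t/2},e^{-t/2})$. If the lift of $f$ sends $z\in\widehat N$ to $gU(1)$, set
\[
\|v\|_{z}=|g^{-1}v|,\qquad V^{s}_{z}=g(\C e_{1})^{2k},\qquad V^{u}_{z}=g(\C e_{2})^{2k},
\]
where $|\cdot|$ is the standard Hermitian norm on $V$. These objects are well defined, continuous in $z$, and $\Gamma$-equivariant. The subspaces $V^{s}_{z}$ and $V^{u}_{z}$ have real dimension $4k$ and are constant along orbits. We have $\|v\|_{\varphi^{t}z}=e^{-t/2}\|v\|_{z}$ on the first and $\|v\|_{\varphi^{t}z}=e^{t/2}\|v\|_{z}$ on the second.

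It follows that $\psi^{t}$ is Anosov, with $\dim E^{s}=2+4k$, $\dim E^{u}=1+4k$, and unstable Jacobian $e^{(2+2k)t}$. The zero section is an invariant copy of $N$, so it contains a reversed pair by Lemma \ref{pair}. Proposition \ref{criterion} completes the proof.
\end{proof}

We record one more consequence, which provides an analytic analogue of the horocycle flow on these four-manifolds.

\begin{cor}\label{horocycle}
Let $M$ be a closed orientable hyperbolic $3$-manifold that fibers over the circle. Then some circle bundle over $M$ carries a locally free, volume-preserving, real-analytic action of the group of orientation-preserving affine maps of $\R$, in which the translation subgroup acts minimally and is uniquely ergodic.
\end{cor}

\begin{proof}
The group $\Gamma$ preserves the orientation of the Cannon--Thurston circle. Let $u^{\tau}$ be the flow of $U$. Theorem \ref{main} gives $\varphi^{t}u^{\tau}\varphi^{-t}=u^{e^{2t}\tau}$, and this defines the action. The orbits of $u^{\tau}$ are the strong unstable leaves of a mixing Anosov flow, so $u^{\tau}$ is uniquely ergodic by the theorem of Bowen and Marcus \cite{BM}. It is minimal because its unique invariant measure $\mu$ has full support.
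\end{proof}

\section{Definitions and Reductions}\label{definitions}

In this section we describe $N$ in terms of horospheres, and we reduce the Anosov property to a statement that does not mention the stable bundle.

\subsection{Definitions}
Let $\langle\cdot,\cdot\rangle$ be the Lorentz form of signature $(n+1,1)$ on $\R^{n+2}$. We take $\HH^{n+1}$ to be one sheet of $\{\langle x,x\rangle=-1\}$, so that $\Isom(\HH^{n+1})$ acts linearly. Fix $o\in\HH^{n+1}$ and put
\[
\LL=\{w:\langle w,w\rangle=0,\ \langle w,o\rangle<0\},\qquad S^{n}=\{\zeta\in\LL:\langle\zeta,o\rangle=-1\}.
\]
The cone $\LL$ is a real-analytic manifold of dimension $n+1$. It is the space of horospheres, with $w$ corresponding to $\{x:\langle x,w\rangle=-1\}$. Each $w\in\LL$ is uniquely of the form $r\zeta$ with $r>0$ and $\zeta\in S^{n}$, and we write $[w]=\zeta$. In these coordinates the restriction of the Lorentz form to $T\LL$ is
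\begin{equation}\label{conemetric}
g_{\LL}=r^{2}g_{S^{n}},
\end{equation}
where $g_{S^{n}}$ is the round metric. This tensor is positive semidefinite, and its kernel is the radial direction.

An isometry $\gamma$ acts on $S^{n}$ by $\gamma\cdot\zeta=[\gamma\zeta]$. Define $j(\gamma,\zeta)>0$ by
\[
\gamma\cdot\zeta=j(\gamma,\zeta)\,\gamma\zeta .
\]
Since $\gamma$ preserves $g_{\LL}$, it acts conformally on $S^{n}$ with factor $j(\gamma,\zeta)$. The round measure $\sigma$ therefore satisfies
\begin{equation}\label{jacobian}
\sigma(\gamma\cdot B)=\int_{B}j(\gamma,\zeta)^{n}\,d\sigma(\zeta).
\end{equation}
As $\gamma(r\zeta)=r\,j(\gamma,\zeta)^{-1}\,\gamma\cdot\zeta$, the analytic density
\[
dw=r^{n-1}\,dr\,d\sigma(\zeta)
\]
on $\LL$ is invariant under $\Isom(\HH^{n+1})$. The map $w\mapsto e^{-t}w$ has Jacobian $e^{-nt}$ with respect to it.

For $w\in\LL$ and $\zeta\in S^{n}$ with $[w]\neq\zeta$ we have $\langle w,\zeta\rangle<0$. We set
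\[
\kappa(w,\zeta)=(-\langle w,\zeta\rangle)^{-n}.
\]
Directly from the definitions,
\begin{equation}\label{kernel}
\kappa(\gamma w,\gamma\cdot\zeta)\,j(\gamma,\zeta)^{n}=\kappa(w,\zeta),\qquad \kappa(e^{-t}w,\zeta)=e^{nt}\kappa(w,\zeta).
\end{equation}

\subsection{Reductions}
The map $(x,v)\mapsto(x-v,[x+v])$ is an equivariant diffeomorphism
\[
T^{1}\HH^{n+1}\longrightarrow\{(w,\zeta)\in\LL\times S^{n}:[w]\neq\zeta\}.
\]
The base point of the vector corresponding to $(w,\zeta)$ is
\begin{equation}\label{basepoint}
x(w,\zeta)=\frac{w}{2}-\frac{\zeta}{\langle w,\zeta\rangle}.
\end{equation}
The geodesic through $(x,v)$ is $x\cosh t+v\sinh t$, so the geodesic flow becomes $(w,\zeta)\mapsto(e^{-t}w,\zeta)$. Consequently $(w,\eta)\mapsto(x(w,c(\eta)),\eta)$ is a $\Gamma$-equivariant homeomorphism from the open set
\[
\widehat N=\{(w,\eta)\in\LL\times S^{1}:[w]\neq c(\eta)\}
\]
onto $\HH^{n+1}\times S^{1}$. From now on we use this model. The group $\Gamma$ acts on $\widehat N$ freely, properly and cocompactly, with quotient $N$. The flow and the factor map lift to
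\[
\varphi^{t}(w,\eta)=(e^{-t}w,\eta),\qquad f(w,\eta)=(w,c(\eta)).
\]

The stable bundle will come from the following standard lemma.

\begin{lem}\label{splitting}
Let $\varphi^{t}$ be a smooth flow on a closed manifold $N$, with nowhere vanishing generator $X$. Let $E^{u}$ be a continuous invariant subbundle that nowhere contains $X$. Put $F=\R X\oplus E^{u}$, and let $\overline{D}\varphi^{t}$ be the induced map on $TN/F$. Suppose that there are $C,\theta>0$ with
\[
\|D\varphi^{-t}|_{E^{u}}\|\leq Ce^{-\theta t},\qquad\|\overline{D}\varphi^{t}\|\leq Ce^{-\theta t}\qquad(t\geq0).
\]
Then $\varphi^{t}$ is Anosov with unstable bundle $E^{u}$, and the projection $E^{s}\to TN/F$ is an isomorphism.
\end{lem}

\begin{proof}
Choose a continuous linear right inverse $\iota:TN/F\to TN$ of the projection. Then $\iota_{t}=D\varphi^{-t}\circ\iota\circ\overline{D}\varphi^{t}$ is also a right inverse, and
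\[
\iota_{t+\tau}-\iota_{t}=D\varphi^{-t}\circ(\iota_{\tau}-\iota)\circ\overline{D}\varphi^{t}.
\]
For $0\leq\tau\leq1$ the maps $\iota_{\tau}-\iota$ are uniformly bounded and take values in $F$. The maps $D\varphi^{-t}|_{F}$ are uniformly bounded for $t\geq0$. So the right side is $O(e^{-\theta t})$, and $\iota_{t}$ converges uniformly as $t\to\infty$ to a continuous right inverse $\iota_{\infty}$. The limit satisfies $D\varphi^{t}\circ\iota_{\infty}=\iota_{\infty}\circ\overline{D}\varphi^{t}$. Its image is a continuous invariant complement to $F$ that is exponentially contracted.
\end{proof}

\section{Proof of Main Theorem}\label{proof}

The main step is to construct charts in which the flow and the group both act linearly.

\begin{prop}\label{atlas}
The space $\widehat N$ has an atlas of charts of the form
\[
(w,\eta)\longmapsto(w,s(w,\eta))\in\LL\times\R
\]
with the following properties.
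\begin{enumerate}
\item Each change of charts is locally of the form $(w,s)\mapsto(w,s+b(w))$ with $b$ real-analytic.
\item Each $\gamma\in\Gamma$ maps the domain of each chart onto the domain of another, and in these two charts it is $(w,s)\mapsto(\gamma w,\pm s)$. The sign is positive exactly when $\gamma$ preserves the orientation of $S^{1}$.
\item The domain of each chart is invariant under the flow, and in the chart $\varphi^{t}(w,s)=(e^{-t}w,e^{nt}s)$.
\end{enumerate}
\end{prop}

The plan is as follows. In Section \ref{sub:measure} we lift the round measure of $S^{n}$ to the circle. In Section \ref{sub:charts} we integrate the kernel $\kappa$ against the lifted measure to define the coordinate $s$, and we prove Proposition \ref{atlas}. In Section \ref{sub:hyperbolicity} we read off the hyperbolicity and the invariant volume from the charts. In Section \ref{sub:conclusion} we identify the underlying smooth manifold.

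\subsection{A measure on the circle}\label{sub:measure}
When almost every point has a single preimage, the measure in the next lemma is the one used in \cite{FMP}, given on arcs by $m(I)=\sigma(c(I))$. Amenability allows us to dispense with that hypothesis.

\begin{lem}\label{measure}
There is a finite Borel measure $m$ on $S^{1}$, with full support and no atoms, such that $c_{*}m=\sigma$ and
\begin{equation}\label{conformalmeasure}
m(\gamma B)=\int_{B}j(\gamma,c(\eta))^{n}\,dm(\eta)
\end{equation}
for every $\gamma\in\Gamma$ and every Borel set $B\subset S^{1}$.
\end{lem}

\begin{proof}
The stabilizer in $\Isom(\HH^{n+1})$ of a point of $S^{n}$ is amenable. Hence the action of $\Gamma$ on $(S^{n},\sigma)$ is amenable in the sense of Zimmer \cite[Section 4.3]{Zi}. We use the following instance of the defining fixed point property. Suppose that $\Gamma$ acts continuously on a compact metric space, and that $\zeta\mapsto A_{\zeta}$ is a Borel family of nonempty compact convex sets of probability measures on that space, with $\gamma_{*}A_{\zeta}=A_{\gamma\cdot\zeta}$. Then there is a measurable map $\zeta\mapsto\nu_{\zeta}$ such that, for almost every $\zeta$, we have $\nu_{\zeta}\in A_{\zeta}$ and $\gamma_{*}\nu_{\zeta}=\nu_{\gamma\cdot\zeta}$ for all $\gamma\in\Gamma$.

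Take $A_{\zeta}$ to be the set of probability measures on $S^{1}$ supported in $c^{-1}(\zeta)$. It is nonempty because $c$ is onto. The family is equivariant, and it is Borel because its graph $\{(\zeta,\nu):c_{*}\nu=\delta_{\zeta}\}$ is closed. Define $m=\int\nu_{\zeta}\,d\sigma(\zeta)$. Then $c_{*}m=\sigma$, so $m$ has no atoms. By \eqref{jacobian},
\[
m(\gamma B)=\int\nu_{\gamma\cdot\zeta}(\gamma B)\,j(\gamma,\zeta)^{n}\,d\sigma(\zeta)=\int\nu_{\zeta}(B)\,j(\gamma,\zeta)^{n}\,d\sigma(\zeta).
\]
This is \eqref{conformalmeasure}, because $c=\zeta$ on the support of $\nu_{\zeta}$. In particular the support of $m$ is $\Gamma$-invariant, and by minimality it is all of $S^{1}$.
\end{proof}

For $w\in\LL$ define a locally finite measure on $S^{1}\setminus c^{-1}([w])$ by
\[
dm_{w}(\eta)=\kappa(w,c(\eta))\,dm(\eta).
\]
Equations \eqref{kernel} and \eqref{conformalmeasure} give
\begin{equation}\label{mw}
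m_{\gamma w}(\gamma B)=m_{w}(B),\qquad m_{e^{-t}w}=e^{nt}m_{w}.
\end{equation}

\begin{lem}\label{analytic}
Let $J\subset S^{1}$ be a compact arc. Then $w\mapsto m_{w}(J)$ is real-analytic on the open set $\{w\in\LL:[w]\notin c(J)\}$.
\end{lem}

\begin{proof}
Fix $w_{0}$ in this set. By compactness there is $\delta>0$ with $-\langle w_{0},c(\eta)\rangle\geq2\delta$ for all $\eta\in J$. Extend the Lorentz form complex bilinearly to $\C^{n+2}$. Since $c(J)$ is bounded, there is a neighborhood of $w_{0}$ in $\C^{n+2}$ on which $|\langle z,c(\eta)\rangle|\geq\delta$ for all $\eta\in J$. On this neighborhood the functions $z\mapsto(-\langle z,c(\eta)\rangle)^{-n}$ are holomorphic and bounded by $\delta^{-n}$. Their integral over $J$ with respect to $m$ is therefore holomorphic. Its restriction to $\LL$ is $m_{w}(J)$.
\end{proof}

\subsection{The analytic structure}\label{sub:charts}

\begin{proof}[Proof of Proposition \ref{atlas}]
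Fix an orientation of $S^{1}$. Call an open arc $I$ \emph{small} if $c(\overline{I})\neq S^{n}$. For a small arc put
\[
W_{I}=\{w\in\LL:[w]\notin c(\overline{I})\}.
\]
The sets $W_{I}\times I$ are open in $\widehat N$ and invariant under the flow. They cover $\widehat N$, by continuity of $c$.

Choose $a\in I$. For $(w,\eta)\in W_{I}\times I$ define
\begin{equation}\label{coordinate}
s_{I,a}(w,\eta)=\int_{a}^{\eta}\kappa(w,c(\eta'))\,dm(\eta').
\end{equation}
This is the $m_{w}$-measure of the subarc of $I$ between $a$ and $\eta$, with a minus sign if $\eta$ precedes $a$. The integrand is positive and continuous on $W_{I}\times\overline{I}$. Since $m$ has no atoms, $s_{I,a}$ is continuous. Since $m$ has full support, $s_{I,a}$ is strictly increasing in $\eta$. Thus $(w,\eta)\mapsto(w,s_{I,a}(w,\eta))$ is a continuous injection between manifolds of dimension $n+2$. By invariance of domain it is a homeomorphism onto an open subset of $\LL\times\R$. These maps are our charts.

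Suppose that $(w_{0},\eta_{0})$ lies in the domains of two charts, with coordinates $s=s_{I,a}$ and $s'=s_{I',a'}$. Let $I_{0}\subset I\cap I'$ be an open arc containing $\eta_{0}$. For $w\in W_{I}\cap W_{I'}$ and $\eta\in I_{0}$ we have
\[
s(w,\eta)-s(w,\eta_{0})=s'(w,\eta)-s'(w,\eta_{0}),
\]
since both sides equal the signed $m_{w}$-measure of the subarc of $I_{0}$ from $\eta_{0}$ to $\eta$. So near $(w_{0},\eta_{0})$ we have $s'=s+b(w)$, where $b(w)=s'(w,\eta_{0})-s(w,\eta_{0})$. The function $b$ is real-analytic by Lemma \ref{analytic}. This proves (1).

If $I$ is small and $\gamma\in\Gamma$, then $\gamma I$ is small and $W_{\gamma I}=\gamma W_{I}$. The first identity in \eqref{mw} gives
\[
s_{\gamma I,\gamma a}(\gamma w,\gamma\eta)=\pm s_{I,a}(w,\eta),
\]
with the sign stated in (2). The second identity in \eqref{mw} gives
\[
s_{I,a}(e^{-t}w,\eta)=e^{nt}s_{I,a}(w,\eta),
\]
which is (3).
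\end{proof}

By Proposition \ref{atlas}, $\widehat N$ is a real-analytic manifold on which $\Gamma$ and the flow act analytically. The action of $\Gamma$ is free, proper and cocompact, and it commutes with the flow. Hence $N$ is a closed real-analytic manifold and $\varphi^{t}$ is a real-analytic flow on it. In a chart, with $w=r\zeta$, the generator of the flow is
\[
X=-r\,\partial_{r}+ns\,\partial_{s}.
\]

\subsection{Hyperbolicity and volume}\label{sub:hyperbolicity}
The changes of charts preserve $\partial_{s}$. This vector field therefore defines a nowhere vanishing analytic vector field $U$ on $\widehat N$, which is everywhere independent of $X$. By Proposition \ref{atlas},
\[
\gamma_{*}U=\pm U,\qquad\varphi^{t}_{*}U=e^{nt}U.
\]
So $E^{u}=\R U$ descends to an invariant analytic line bundle on $N$. The condition $\|U\|=1$ defines a norm on it, which $D\varphi^{t}$ multiplies by exactly $e^{nt}$. If $\Gamma$ preserves the orientation of $S^{1}$, then $U$ itself descends to $N$.

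The projection $P:\widehat N\to\LL$, $P(w,\eta)=w$, is a $\Gamma$-equivariant analytic submersion with $\ker DP=\R U$. The tensor $g=P^{*}g_{\LL}$ is $\Gamma$-invariant and descends to $N$. By \eqref{conemetric} it is positive semidefinite, its kernel is $F=\R X\oplus E^{u}$, and
\[
(\varphi^{t})^{*}g=e^{-2t}g.
\]
Thus $g$ defines a norm on $TN/F$, which the flow multiplies by exactly $e^{-t}$. By Lemma \ref{splitting}, the flow is Anosov with unstable bundle $E^{u}$, and $E^{s}$ projects isomorphically onto $TN/F$. Define a continuous Riemannian metric by using $g$ on $E^{s}$, giving $X$ and $\pm U$ length one, and making the three summands orthogonal. This proves part (1) of Theorem \ref{main}.

Next consider the positive analytic density $dw\,|ds|$ in a chart. The changes of charts preserve it, and so does $\Gamma$. The flow preserves it too, since it multiplies $dw$ by $e^{-nt}$ and $|ds|$ by $e^{nt}$. After normalization we obtain a $\varphi^{t}$-invariant analytic volume $\mu$ on $N$. The flow of $U$ is locally a translation in $s$, so it also preserves this density. This proves part (3) and the first assertion of part (2).

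For fixed $w$, the function $s_{I,a}(w,\cdot)$ carries $m_{w}|_{I}$ to Lebesgue measure on an interval. The lift of $\mu$ to $\widehat N$ is therefore a constant multiple of $\kappa(w,c(\eta))\,dw\,dm(\eta)$. Since $c_{*}m=\sigma$, its image under $f$ is a constant multiple of $\kappa(w,\zeta)\,dw\,d\sigma(\zeta)$. By \eqref{jacobian} and \eqref{kernel}, this measure on $T^{1}\HH^{n+1}$ is invariant under the transitive action of $\Isom(\HH^{n+1})$. So it is a multiple of the Liouville measure, which completes the proof of part (2).

\subsection{Conclusion}\label{sub:conclusion}
It remains to prove part (4). Let $\pi:N\to M$ be the projection of the topological circle bundle, which is induced by $(w,\eta)\mapsto x(w,c(\eta))$. Its formula involves the Peano curve, so we have to smooth it.

Give $S^{1}$ the smooth structure in which $m$ is arc length. By \eqref{coordinate}, the function $s_{I,a}$ then has continuous partial derivatives in $w$ and in $\eta$, and
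\[
\frac{\partial s_{I,a}}{\partial\eta}=\kappa(w,c(\eta))>0.
\]
Hence $(w,\eta)$ are $C^{1}$ coordinates for our analytic structure. The level sets of $\eta$ descend to a $C^{1}$ foliation $\mathcal F$ of $N$. For fixed $\eta$, the map $w\mapsto x(w,c(\eta))$ is a diffeomorphism from $\{w:[w]\neq c(\eta)\}$ onto $\HH^{n+1}$. By \eqref{basepoint} its derivative is jointly continuous in $(w,\eta)$. So $\pi$ has a continuous derivative along $\mathcal F$, which maps each tangent space of $\mathcal F$ isomorphically onto the corresponding tangent space of $M$.

Embed $M$ in a Euclidean space. Mollify $\pi$ in finitely many $(w,\eta)$-coordinate patches, combine the results with a fixed partition of unity, and compose with the nearest point retraction onto $M$. This gives $C^{1}$ maps $N\to M$ that converge uniformly to $\pi$, and whose derivatives along $\mathcal F$ converge uniformly to that of $\pi$. A sufficiently close approximation is a submersion homotopic to $\pi$. Approximating it in the $C^{1}$ topology, we obtain a $C^{\infty}$ submersion $\pi':N\to M$ homotopic to $\pi$.

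By Ehresmann's theorem, $\pi'$ is a smooth fiber bundle whose fiber is a closed $1$-manifold. The bundle $\pi$ has connected fibers, so $\pi$ and $\pi'$ are surjective on fundamental groups. The homotopy exact sequence then shows that the fiber of $\pi'$ is connected. It is therefore a circle, and the proof of Theorem \ref{main} is complete.

\end{document}
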